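\documentclass[oneside,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\usepackage[a4paper]{geometry}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\e}{\varepsilon}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\jac}{Jac}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\numberwithin{equation}{section}

\title[Differentiable rigidity in $\Aut(\C^2)$]{Differentiable rigidity for polynomial automorphisms of $\C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

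\begin{abstract}
We show that two polynomial automorphisms of $\C^2$ of positive entropy which are $C^1$ conjugate are polynomially conjugate, up to complex conjugation. This solves a problem of Friedland and Milnor. It is enough that the conjugacy be defined on the closure of the set of saddle points and be differentiable, with invertible differential, at one saddle.

We also answer two questions about a single automorphism. Its forward Julia set is nowhere subordinate to a holomorphic foliation. If one slice of this set lies in a smooth curve, the automorphism is conjugate to a real map of maximal entropy.

The proofs rest on an algebraization theorem for pairs of entire curves that agree at homoclinic points.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Rigidity of conjugacies}
An element of the group $\Aut(\C^2)$ of polynomial automorphisms is \emph{loxodromic} if its topological entropy is positive. We write $\overline g$ for the automorphism whose coefficients are the complex conjugates of those of $g$. Friedland and Milnor raised the problem of classifying loxodromic automorphisms up to real differentiable conjugacy, and solved it in degree $2$: the $C^1$ conjugacy class of a quadratic H\'enon map $g$ only contains the polynomial conjugacy classes of $g$ and $\overline g$ \cite[Thm 7.5]{FM}.

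In higher degree, the closest results are due to Cantat and Dujardin. They proved that holomorphic conjugacies are polynomial \cite{CD1}. They then treated global real-analytic conjugacies, provided some saddle point has two non-real multipliers \cite[Thms A and 7.1]{CD2}. For $C^1$ conjugacies, they showed that each class is finite among compositions of H\'enon maps with given multidegree and multi-Jacobian \cite[Thm C]{CD3}. The last paper also shows that a generic H\'enon map is determined by its multipliers. Here we settle the problem in general. Call a map \emph{antipolynomial} if its complex conjugate is polynomial.

\begin{mthm}\label{A}
Let $f$ and $g$ be loxodromic automorphisms of $\C^2$, conjugate by a $C^1$ diffeomorphism $\varphi$ of $\C^2$. Then $f$ is conjugate in $\Aut(\C^2)$ to $g$ or to $\overline g$. If $\varphi$ is real-analytic, it is itself a polynomial or antipolynomial automorphism.
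\end{mthm}

The last assertion fails for $C^\infty$ conjugacies, which can be modified along the orbit of a small ball that escapes to infinity in both time directions. The first one follows from a much more local statement. Let $J^*_f$ be the closure of the set of saddle periodic points of $f$.

\begin{mthm}\label{B}
Let $f,g$ be loxodromic and let $\varphi\colon J^*_f\to J^*_g$ be a homeomorphism with $\varphi\circ f=g\circ\varphi$. Suppose that there are a saddle periodic point $p$ of $f$ and an invertible $\R$-linear map $T\colon \C^2\to\C^2$ such that
\begin{equation}\label{eq:diff}
\varphi(z)=\varphi(p)+T(z-p)+o(\norm{z-p})\quad\text{as } z\to p\text{ in }J^*_f.
\end{equation}
Then $\varphi$ is the restriction of a polynomial or antipolynomial automorphism of $\C^2$ that conjugates $f$ to $g$.
\end{mthm}

No hyperbolicity or non-resonance condition is required. Some assumption like \eqref{eq:diff} is necessary, because hyperbolic automorphisms are structurally stable on $J^*$. The propagation of differentiability from a single point is a familiar phenomenon \cite{Tukia,FP}; the difficulty here is to reach an algebraic conclusion.

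\subsection{Local foliations}
The forward Julia set $J^+$ is \emph{subordinate} to a foliation of an open set $\Omega$ if $J^+\cap\Omega$ is a non-empty union of leaves. Isolated singularities are allowed. Question 31 in \cite{list} asks whether this can happen for a holomorphic foliation. It is excluded in \cite{CD2} when $\Omega=\C^2$, even for real-analytic foliations, and for smaller $\Omega$ under additional dynamical hypotheses. The answer is always negative.

\begin{mthm}\label{C}
Let $f$ be loxodromic. In no open set $\Omega$ is $J^+$ subordinate to a holomorphic foliation. If $\Omega$ meets $J^*$, the same holds for real-analytic foliations with complex leaves.
\end{mthm}

\subsection{Real Julia slices}
Let $G^+$ be the forward Green function. Following \cite{CD2}, $f$ is \emph{unstably real} if, for some holomorphic disk $\Delta$, the support of $dd^c(G^+|_\Delta)$ is non-empty and lies in a $C^1$ curve. The next theorem answers the first two questions of \cite[\S 2.5]{CD2}. We do not answer the third one, which concerns maps with real multipliers.

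\begin{mthm}\label{D}
An unstably real loxodromic automorphism is conjugate in $\Aut(\C^2)$ to an automorphism with real coefficients such that $J^*\subset\R^2$. In particular its Jacobian is real, and this real model has maximal entropy on $\R^2$.
\end{mthm}

\subsection{An algebraization theorem}\label{ss:alg}
Let $f$ be a composition of H\'enon maps, of degree $d$, and let $p$ be a saddle fixed point with multipliers $\abs\nu<1<\abs\lambda$. The manifolds $W^u(p)$ and $W^s(p)$ are parametrized by injective holomorphic immersions $\psi^u,\psi^s\colon\C\to\C^2$ sending $0$ to $p$, with
\[
f(\psi^u(t))=\psi^u(\lambda t),\qquad f(\psi^s(s))=\psi^s(\nu s).
\]
The \emph{homoclinic set} $H$ consists of the pairs $(t,s)\neq(0,0)$ such that $\psi^u(t)=\psi^s(s)$ and the derivatives $\dot\psi^u(t)$, $\dot\psi^s(s)$ are independent. Define $\rho_u,\rho_s>0$ by $\abs\lambda^{\rho_u}=\abs\nu^{-\rho_s}=d$. A pair of entire curves $\xi^u,\xi^s\colon\C\to\PP^m$ has \emph{finite type} if there are holomorphic lifts $V^u,V^s\colon \C\to\C^{m+1}\setminus\{0\}$ and a number $k$ such that
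\begin{equation}\label{eq:type}
\log\norm{V^u(t)}\le k\abs t^{\rho_u}+O(1),\qquad \log\norm{V^s(s)}\le k\abs s^{\rho_s}+O(1).
\end{equation}
The pair $(\psi^u,\psi^s)$ is an example, since $\log^+\norm{f(z)}\le d\log^+\norm z+O(1)$.

\begin{mthm}\label{E}
If $(\xi^u,\xi^s)$ has finite type and $\xi^u(t)=\xi^s(s)$ for all $(t,s)\in H$, then the Zariski closure of $\xi^u(\C)$ has dimension at most $2$.
\end{mthm}

This theorem is used three times. It shows that the stable directions at homoclinic points never depend analytically on the point of $W^u(p)$ (Theorem~\ref{thm:line}). It rules out invariant affine connections. Finally, it shows that a conjugacy which is holomorphic along $W^u(p)$ and $W^s(p)$ is polynomial.

In Theorem~\ref{B}, the map $\varphi$ is only $\R$-linear in the parameters $t$ and $s$. If it is $\C$-linear in one of them but not in the other, then the stable or unstable directions are analytic. If it is neither linear nor antilinear in both, its $2$-jet defines an invariant connection. Both situations are therefore impossible.

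Several ingredients come from elsewhere. Proving algebraicity by a dimension count is Siegel's method \cite{Siegel}. Recovering joint regularity from regularity along two transverse families of curves is the theme of Journ\'e's lemma \cite{Journe}; see \cite{dlL,NT} for analytic and Cantor set versions. The normalization in Lemma~\ref{lem:balanced} is that of \cite{BLY,Forster}. The stable direction along an unstable manifold is analogous to the templates of Tsujii and Zhang \cite{TZ}. The principle that a non-smooth template forces a conjugacy to preserve additional data is used for Anosov flows by Gogolev, Leguil and Rodriguez Hertz \cite{GLRH}. The idea of turning an exotic conjugacy into an invariant foliation, and then appealing to Brunella's theorem, is taken from \cite{CD2}.

\subsection{Plan of the paper}
Section~\ref{sec:hom} describes the local structure of $H$. Theorem~\ref{E} is proved in Section~\ref{sec:alg}, except for a counting result which is deferred to Appendix~\ref{app}. Section~\ref{sec:fol} deals with line fields and connections, and contains the proof of Theorem~\ref{C}. In Section~\ref{sec:conf} we study conjugacies that are conformal in one direction and deduce Theorem~\ref{D}. Theorems~\ref{B} and~\ref{A} are obtained in Section~\ref{sec:nonconf}.

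\subsection{Notation and background}
We write $\D_r=\{\abs\zeta<r\}$ and $\D=\D_1$. The Zariski topology is the complex algebraic one. The Riesz measure of a subharmonic function $u$ is $\frac1{2\pi}\Delta u$. Every loxodromic automorphism is conjugate to a composition of H\'enon maps \cite{FM}, and the sets $K^\pm$, $J^\pm=\partial K^\pm$ and $J^*$ do not change under iteration. So we work in the setting of \S\ref{ss:alg}. Each statement about $f$ has a \emph{mirror version}, obtained by applying it to $f^{-1}$. We use the following facts.
\begin{enumerate}[(F1)]
\item The function $G^+\geq 0$ is continuous and plurisubharmonic, vanishes exactly on $K^+$, is pluriharmonic elsewhere, and satisfies $G^+\circ f=dG^+$. The sets $K^-\cap\{G^+\le c\}$ are compact. No algebraic curve is $f$-invariant \cite{BS1}; hence $W^u(p)$ and $J^*$ are Zariski dense.
\item The manifold $W^s(p)$ is dense in $J^+$ \cite{BS2}. It has a transverse intersection with every holomorphic disk on which $G^+$ is not harmonic. The transverse homoclinic points of $p$ form a dense subset of $J^*$, and $f|_{J^*}$ has entropy $\log d$ (\cite{BLS}; see also \cite[\S 2.1]{CD2}).
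\item No singular algebraic foliation of $\C^2$ is $f$-invariant \cite{Brunella}.
\end{enumerate}

\section{The homoclinic set}\label{sec:hom}

Let $A$ and $B$ be the projections of $H$ to the $t$-line and to the $s$-line. They are non-empty, and $\lambda A=A$, $\nu B=B$, so both accumulate at $0$. For $a\in A$ and $b\in B$, let $(a,s_a)$ and $(t_b,b)$ be the corresponding points of $H$. Put $E^s(a)=[\dot\psi^s(s_a)]\in\PP^1$.

\subsection{Inclination estimates}
By \cite[Lem. 1.12]{DF}, there are holomorphic coordinates centered at $p$ in which
\[
f(x,y)=\big(\lambda x(1+xy\,\epsilon_1(x,y)),\ \nu y(1+xy\,\epsilon_2(x,y))\big).
\]
After a homothety, the chart contains $\mathbb B=\{\abs x,\abs y\le4\}$ and $f^{\pm1}(\mathbb B)$, and the $\epsilon_i$ are as small as we like there. We normalize $\psi^u(t)=(t,0)$ and $\psi^s(s)=(0,s)$. For some $\theta<1$, the map $f$ multiplies $\abs x$ by at least $\theta^{-1}$ and $\abs y$ by at most $\theta$. If an orbit $(x_j,y_j)$ stays in $\mathbb B$ for $0\le j<n$, then $x_jy_j=O(\theta^n)$ for these $j$. Therefore
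\begin{equation}\label{eq:passage}
x_n=\lambda^nx_0(1+O(n\theta^n)),\qquad y_n=\nu^ny_0(1+O(n\theta^n)).
\end{equation}
We may assume that both error terms are always smaller than $1/10$. Then a point of $\mathbb B$ with $\abs{x_0}\le\frac72\abs\lambda^{-n}$ stays in $\mathbb B$ until time $n$.

\begin{lem}\label{lem:incl}
Let $\gamma\colon(\C,0)\to\C^2$ be a holomorphic germ, transverse to $W^s(p)$ at $\gamma(0)=\psi^s(b)$. There is a unique $\kappa\neq0$ such that $\gamma_n(\tau):=f^n(\gamma(\kappa\lambda^{-n}\tau))$ converges to $\psi^u(\tau)$ locally uniformly on $\C$. Moreover $y\circ\gamma_n=\nu^n(b+o(1))$ uniformly on $\overline\D_3$. If $\abs b<4$, then $\kappa=1/(x\circ\gamma)'(0)$.
\end{lem}

\begin{proof}
Replacing $\gamma(\tau)$ by $f^N(\gamma(\lambda^{-N}\tau))$, we may assume $\abs b<4$. The assertions on $\overline\D_3$ follow from \eqref{eq:passage}. The convergence spreads to $\C$ because $\gamma_{n+1}(\lambda\tau)=f(\gamma_n(\tau))$.
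\end{proof}

Transverse intersections persist. So, for each $a\in A$ and all large $n$, there is a transverse intersection
\begin{equation}\label{eq:persist}
\gamma_n(\tau_n)=\psi^s(s_n)\quad\text{with}\quad \tau_n=\tau_n(a)\to a,\quad s_n\to s_a.
\end{equation}

For $b\in B$, apply the lemma to $\gamma(\tau)=\psi^u(t_b+\tau)$; for $a\in A$, apply its mirror version. We get curves
\begin{equation}\label{eq:curves}
\gamma^b_n(\tau)=\psi^u(\lambda^nt_b+\kappa_b\tau)\to\psi^u(\tau),\qquad
\eta^a_n(\tau)=\psi^s(\nu^{-n}s_a+\kappa'_a\tau)\to\psi^s(\tau).
\end{equation}
By uniqueness, $\kappa_{\nu b}=\kappa_b$ and $\kappa'_{\lambda a}=\kappa'_a$.

Now fix $(t,s)\in H$ and let $z=\psi^u(t)$. For a fixed large $N$, the functions $X=\lambda^{-N}x\circ f^N$ and $Y=\nu^Ny\circ f^{-N}$ are local coordinates centered at $z$. By Lemma~\ref{lem:incl},
\begin{equation}\label{eq:XY}
X\circ\eta^a_n=\lambda^{-n}(a+o(1)),\qquad Y\circ\gamma^b_n=\nu^n(b+o(1)),
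\end{equation}
uniformly near $s$ and near $t$ respectively.

\subsection{Self-similarity}

\begin{lem}\label{lem:zoom}
For each $t\in A$ there are $\kappa\ne0$ and a holomorphic germ $E_0\colon(\C,t)\to\PP^1$, with $E_0(t)=E^s(t)$, having the following property. For every $a\in A$ there is a sequence $(a_n)$ in $A$ such that
\[
a_n=t+\kappa\lambda^{-n}(a+o(1)),\qquad \dist(E^s(a_n),E_0(a_n))=o(\abs\lambda^{-n}).
\]
\end{lem}

\begin{proof}
Let $E_0=\ker dX$ along $\psi^u$, and $\kappa=1/(X\circ\psi^u)'(t)$. For large $n$, the curves $\psi^u$ and $\eta^a_n$ cross transversally at parameters converging to $t$ and $s$. Call the first one $a_n$. Then \eqref{eq:XY} gives the first estimate. By Cauchy's inequality it also gives $(X\circ\eta_n^a)'=o(\abs\lambda^{-n})$ near $s$, which is the second one.
\end{proof}

We say that $A$ (or $B$) is \emph{real} if it lies in a real line through $0$.

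\begin{lem}\label{lem:dich}
If $A$ is not real, then a real-analytic germ at $0\in\C$ that vanishes on $A$ is zero.
\end{lem}

\begin{proof}
Near $0$, the zero set of a non-zero germ is contained in the union of $\{0\}$ and finitely many disjoint smooth arcs. If it contains $A$ near $0$, then $A$ lies in one smooth arc near some point $t\in A$. Apply Lemma~\ref{lem:zoom} along a subsequence with $\lambda^n/\abs\lambda^n\to1$. It shows that $\kappa a$ is tangent to this arc at $t$ for every $a\in A$. So $A$ is real.
\end{proof}

Keep $(t,s)$ and $z$ as above. For $a\in A$, $b\in B$ and large $m,n$, the curves $\gamma^b_n$ and $\eta^a_m$ cross at parameters close to $t$ and $s$. Their intersection $z^{a,b}_{m,n}$ is a transverse homoclinic point.

\begin{lem}\label{lem:product}
Suppose that neither $A$ nor $B$ is real. Let $F$ be a real-analytic germ at $z$ such that $F(z^{a,b}_{m,n})=O(\abs\lambda^{-km}+\abs\nu^{kn})$ for each $(a,b)\in A\times B$. Then $F$ vanishes to order at least $k$ at $z$. In particular, a real-analytic function on $\C^2$ that vanishes on $J^*$ is zero.
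\end{lem}

\begin{proof}
Choose $m_i,n_i\to\infty$ such that $\abs\nu^{-n_i}(\lambda^{-m_i},\nu^{n_i})$ converges to some $(\alpha,\beta)\in(\C^*)^2$. Write $F$ in the coordinates $(X,Y)$. If its lowest homogeneous term had degree less than $k$, this term would vanish on $\alpha A\times\beta B$, by \eqref{eq:XY}. Applying Lemma~\ref{lem:dich} in each variable, we see that this is impossible.
\end{proof}

\section{Algebraization}\label{sec:alg}

\subsection{Plaques}
A \emph{horizontal plaque} is a holomorphic graph $y=\upsilon(x)$ over $\D_2$, with $\abs\upsilon<1/10$, which is the image under $\psi^u$ of a domain of $\C$. \emph{Vertical plaques} are defined in the mirror way. Since $\abs{\upsilon'}\le1/10$ on $\D$, a horizontal and a vertical plaque meet at exactly one point, and they do so transversally. Two horizontal plaques are \emph{$\delta$-close} if some vertical plaque meets them at points whose $y$-coordinates differ by at most $\delta$.

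\begin{pro}\label{pro:plaques}
There are $C,\alpha>0$ and, for infinitely many $n$, a finite family $\mathcal U$ of disjoint horizontal plaques avoiding $p$, such that:
\begin{enumerate}[\rm(1)]
\item $\#\mathcal U\ge d^n/C$, and all plaques of $\mathcal U$ lie in $\psi^u(\D_{C\abs\lambda^n})$;
\item for every $\delta>0$, each plaque of $\mathcal U$ is $\delta$-close to at most $C(\delta^\alpha\#\mathcal U+1)$ plaques of $\mathcal U$.
\end{enumerate}
\end{pro}

This is proved in Appendix~\ref{app}. The mirror version gives families $\mathcal S$ of vertical plaques, and we take the same $\alpha$ for both.

\subsection{Three elementary lemmas}

\begin{lem}\label{lem:riesz}
Let $V\colon\C\to\C^N$ be an entire map whose image spans $\C^N$. There is a constant $C_V$ such that, for every non-zero linear map $\Theta$ on $\C^N$ and every $R\ge1$, the Riesz mass of $\log\norm{\Theta V}$ in $\D_R$ is at most $\sup_{\D_{eR}}\log\norm V+C_V$.
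\end{lem}

\begin{proof}
We may assume $\norm\Theta=1$. Then $\abs{\langle V,w\rangle}\le\norm{\Theta V}\le\norm V$ for some unit vector $w$. As $w$ varies, the functions $\langle V,w\rangle$ form a compact family of non-zero entire functions. So the mean of $\log\abs{\langle V,w\rangle}$ over $\D$ is bounded below. Jensen's formula concludes.
\end{proof}

\begin{lem}\label{lem:interp}
Let $F\colon\D\to\C^N$ be holomorphic with $\norm F\le1$. Suppose that $\norm F\le\e$ at $m$ points of $\D_{1/10}$ whose mutual distances are at least $\delta\in(0,1]$. Then $\norm F\le4^{-m}+\e\delta^{-m}$ on $\overline\D_{1/10}$.
\end{lem}

\begin{proof}
On $\overline\D_{1/10}$, the Lagrange interpolant at these points has norm at most $m\e(5\delta)^{1-m}\le\e\delta^{-m}$. By Hermite's integral formula, the remainder is at most $\frac{10}9(\frac29)^m\le4^{-m}$.
\end{proof}

\begin{lem}\label{lem:balanced}
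Let $(w_i)$ be a finite family of non-zero vectors of $\C^N$, of which every hyperplane contains a proportion at most $1/(2N)$. After applying a suitable $\Theta\in\mathrm{SL}_N(\C)$ to the family, the mean of $\norm{\pi w_i}^2/\norm{w_i}^2$ equals $\operatorname{rank}(\pi)/N$ for every orthogonal projection $\pi$.
\end{lem}

\begin{proof}
Take $\norm{w_i}=1$. By compactness there is $c\in(0,1)$ such that, for every unit vector $w$, the inequality $\abs{\langle w_i,w\rangle}<c$ holds for a proportion at most $1/(2N)$ of the indices. So, for $\Theta\in\mathrm{SL}_N(\C)$, we have $\norm{\Theta w_i}\ge c\norm\Theta$ outside such a proportion. We also have $\norm{\Theta w_i}\ge\norm\Theta^{1-N}$ for all $i$. Hence the mean of $\log\norm{\Theta w_i}$ is at least $\log c+\frac12\log\norm\Theta$, and it attains its minimum at some $\Theta$. It remains to differentiate along $r\mapsto\exp\big(r(\pi-\frac{\operatorname{rank}\pi}{N}\mathrm{id})\big)\Theta$.
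\end{proof}

\subsection{Proof of Theorem~\ref{E}}

\begin{pro}\label{pro:dim}
Let $V^u,V^s\colon\C\to\C^N\setminus\{0\}$ be entire maps satisfying \eqref{eq:type} with $k\ge2$. Suppose that $V^u(t)$ and $V^s(s)$ are proportional for all $(t,s)\in H$. Then the span of $V^u(\C)$ has dimension $O(k^2\log^3k)$, where the implied constant depends only on $(f,\psi^u,\psi^s)$.
\end{pro}

Theorem~\ref{E} follows by applying this to the $j$-th tensor powers of the lifts. Indeed, the Hilbert function of the Zariski closure of $\xi^u(\C)$ is then $O(j^2\log^3j)$.

\begin{proof}
We may assume that $k$ is large. Since $A$ and $B$ accumulate at $0$, the same linear forms vanish on $V^u(\C)$ and on $V^s(\C)$. So we may assume that both sets span $\C^N$.

Choose families $\mathcal U$ and $\mathcal S$ as in Proposition~\ref{pro:plaques}, with very large cardinalities depending on $k$, $V^u$ and $V^s$. Call \emph{nodes} the $\#\mathcal U\cdot\#\mathcal S$ intersection points. Each node is a transverse homoclinic point, so it determines a line $\C V^u(t)=\C V^s(s)$.

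\smallskip
\noindent\textbf{Step 1.-- Normalization.}
By Lemma~\ref{lem:riesz}, for every $\Theta\ne0$, the total Riesz mass of $\log\norm{\Theta V^u}$ on the plaques of $\mathcal U$ is at most $C_0k\#\mathcal U$. Here $C_0$ depends only on $(f,\psi^u,\psi^s)$, because the additive constants are absorbed when $\#\mathcal U$ is large. The same holds for $\mathcal S$.

Taking for $\Theta$ a linear form, we see that a hyperplane contains the lines of a proportion at most $C_0k/\#\mathcal S\le1/(2N)$ of the nodes. After a linear change of coordinates, the lines of the nodes thus satisfy the conclusion of Lemma~\ref{lem:balanced}. The mass bounds are unaffected.

For $U\in\mathcal U$, view $V^u$ as a function of the coordinate $x$ on $U$. Put $V_U=e^{-h}V^u$ on $\D$, where $h$ is holomorphic and $\operatorname{Re}h$ is the Poisson integral of $\log\norm{V^u}$. Then $\log\norm{V_U}\le0$ is the Green potential of the Riesz measure. Its mean on the circle $\abs x=1/10$ is at least $-\log10$ times the mass. So there is an integer $m_1$, with $k\le m_1=O(k)$, such that
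\begin{equation}\label{eq:notsmall}
\max_{\overline\D_{1/10}}\norm{V_U}>2\cdot4^{-m_1}
\end{equation}
for at least $99\%$ of the plaques $U$. We define $V_S$ for $S\in\mathcal S$ in the same way, with the same conclusion.

\smallskip
\noindent\textbf{Step 2.-- Good nodes.}
Set $\delta_j=j^{-3/\alpha}$ and $\e=4^{-m_1}\delta_{m_1}^{m_1}$. Let $m$ and $m'$ be the least integers such that
\begin{equation}\label{eq:mm}
4^{-m}\le\e/4,\qquad 10^{-m'}\e^{-1}\delta_m^{-m}\le\e/4.
\end{equation}
Then $m=O(k\log k)$ and $m'=O(k\log^2k)$. Since our families are large, for $j\in\{m_1,m\}$ each plaque is $\delta_j$-close to a proportion $O(j^{-3})$ of its family.

In particular, any subfamily of proportion at least $1\%$ contains $m_1$ plaques no two of which are $\delta_{m_1}$-close. By Lemma~\ref{lem:interp}, if $U$ satisfies \eqref{eq:notsmall}, then $\norm{V_U}\ge\e$ at $99\%$ or more of its nodes. The same is true for vertical plaques. Call the node $U\cap S$ \emph{good} if both $\norm{V_U}$ and $\norm{V_S}$ are at least $\e$ there, and \emph{bad} otherwise. At most $4\%$ of the nodes are bad.

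\smallskip
\noindent\textbf{Step 3.-- Sampling.}
Pick $S_1,\dots,S_{2m}\in\mathcal S$ independently and uniformly. The probability that two of them are $\delta_m$-close is $O(1/m)$, hence less than $1/2$. By Markov's inequality, the probability that more than $8\%$ of their nodes are bad is at most $1/2$. Fix a choice for which neither event occurs. Let $\mathcal U'$ be the set of plaques $U$ for which at least $m$ of the nodes $U\cap S_i$ are good. It contains at least $84\%$ of $\mathcal U$.

\smallskip
\noindent\textbf{Step 4.-- Conclusion.}
Let $\Pi\subset\C^N$ be spanned by the first $m'$ Taylor coefficients at $0$ of all the $V_{S_i}$, so that $\dim\Pi\le2mm'$. Let $\pi$ be the orthogonal projection onto $\Pi^\perp$. By the Schwarz lemma, $\norm{\pi V_{S_i}}\le10^{-m'}$ on $\D_{1/10}$. At a good node $U\cap S_i$ we get
\[
\norm{\pi V_U}\le\frac{\norm{\pi V_U}}{\norm{V_U}}=\frac{\norm{\pi V_{S_i}}}{\norm{V_{S_i}}}\le10^{-m'}\e^{-1}.
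\]
For $U\in\mathcal U'$, Lemma~\ref{lem:interp} and \eqref{eq:mm} now give $\norm{\pi V_U}\le\e/2$ on $\D_{1/10}$. Thus $\norm{\pi V_U}\le\frac12\norm{V_U}$ at every good node of such a plaque. These nodes make up at least $80\%$ of all nodes. The normalization of Step 1, applied to $\mathrm{id}-\pi$, yields
\[
\frac{\dim\Pi}N\ge\frac45\cdot\frac34>\frac12 .
\]
Hence $N\le4mm'=O(k^2\log^3k)$.
\end{proof}

\subsection{Invariant surfaces}
The next two lemmas are used to apply Theorem~\ref{E}.

\begin{lem}\label{lem:growth}
Let $w\colon(\C,0)\to\C^m$ be a holomorphic germ such that
\[
w(\lambda t)=P_1(\psi^u(t))\,w(t)+P_0(\psi^u(t)),
\]
where the matrix $P_1$ and the vector $P_0$ are polynomial. Then $w$ extends to an entire map, and $\log^+\norm{w(t)}=O(1+\abs t^{\rho_u})$.
\end{lem}

\begin{proof}
The equation provides the extension. It also shows that the supremum of $\log^+\norm w$ on $\D_{\abs\lambda^n}$ increases by $O(d^n)$ when $n$ increases by $1$.
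\end{proof}

\begin{lem}\label{lem:graph}
Let $\mathcal Y$ be $\PP^1$ or $\C^m$. Let $Z\subset\C^2\times \mathcal Y$ be an irreducible algebraic surface that dominates $\C^2$. Suppose that $Z$ is invariant under an algebraic automorphism of $\C^2\times \mathcal Y$ lifting $f$. Then $Z$ is the graph of a rational map $\C^2\dashrightarrow \mathcal Y$, which is polynomial if $\mathcal Y=\C^m$.
\end{lem}

\begin{proof}
Let $\Omega$ be the largest Zariski open set over which $Z\to\C^2$ is finite and \'etale. It is non-empty and $f$-invariant, so its complement is finite by (F1). Thus $\Omega$ is simply connected, and the connected covering $Z|_\Omega\to\Omega$ has degree $1$. Finally, regular functions on $\Omega$ are polynomials.
\end{proof}

\section{Line fields and connections}\label{sec:fol}

\subsection{The stable direction is never analytic}

\begin{thm}\label{thm:line}
There is no real-analytic germ $E\colon(\C,0)\to\PP^1$ such that $E(a)=E^s(a)$ for all $a\in A$ close to $0$.
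\end{thm}

\begin{proof}
Suppose that $E$ is such a germ.

\smallskip
\noindent\textbf{Step 1.--} We may assume that $E$ is holomorphic. If $A$ is real, replace $E$ by the holomorphic extension of its restriction to the line containing $A$.

If $A$ is not real, we use a variant of an argument of Ghys \cite{Ghys} (compare \cite[Lem. 5.4]{CD2}). Let $t\in A$ be small. Apply Lemma~\ref{lem:zoom} along a subsequence with $\lambda^n/\abs\lambda^n\to1$. It shows that the differentials of $E$ and $E_0$ at $t$ agree on $\kappa A$, which spans $\C$ over $\R$. So $\overline\partial E$ vanishes on $A$ near $0$. By Lemma~\ref{lem:dich} it vanishes identically.

\smallskip
\noindent\textbf{Step 2.--} The relation $Df_{\psi^u(t)}E(t)=E(\lambda t)$ holds for small $t\in A$, hence near $0$. If $v$ is a non-vanishing holomorphic lift of $E$, then $Df_{\psi^u(t)}v(t)=c(t)v(\lambda t)$ with $c(0)\neq 0$. Multiplying $v$ by $\prod_{j\ge1}\big(c(\lambda^{-j}t)/c(0)\big)$ makes $c$ constant. By Lemma~\ref{lem:growth}, $v$ extends to $\C$, and the equation shows that it has no zeros.

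Consider the curves $(\psi^u,[v])$ and $(\psi^s,[\dot\psi^s])$ in $\C^2\times\PP^1$. They agree on $H$. In the Segre embedding of $\PP^2\times\PP^1$ they form a pair of finite type, by Lemma~\ref{lem:growth} and Cauchy's inequality. The Zariski closure of the first curve is irreducible and dominates $\C^2$, so by Theorem~\ref{E} it is a surface. It is invariant under the map induced by $Df$. By Lemma~\ref{lem:graph}, it defines an $f$-invariant algebraic foliation. This contradicts (F3).
\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Suppose that $J^+$ is subordinate to $\mathcal F$ in $\Omega$. Shrinking $\Omega$, we may assume that $\mathcal F$ is regular. For every saddle $p$, each disk in $W^s(p)\cap\Omega$ lies in a leaf. Otherwise its saturation would give interior points to $J^+$, as observed in \cite[Prop. 4.1]{CD2}.

If $\mathcal F$ is real-analytic and $\Omega$ meets $J^*$, choose $p$ in $\Omega$. The tangent line to $\mathcal F$ at $\psi^u(t)$ then contradicts Theorem~\ref{thm:line}.

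Now let $\mathcal F$ be holomorphic and $\Omega$ arbitrary. Choose $\gamma$ as in Lemma~\ref{lem:incl} with $\gamma(0)\in\Omega$. Let $v_0(\tau)\neq0$ be tangent to $\mathcal F$ at $\gamma(\kappa\tau)$ and holomorphic in $\tau$. Define vector fields $v_n$ along $\gamma_n$ by $v_{n+1}(\lambda\tau)=Df_{\gamma_n(\tau)}v_n(\tau)$, and write $\norm\cdot_r$ for the supremum norm on $\D_r$. There are $C,c>0$ such that, for large $n$,
\[
\norm{v_{n+1}}_{\abs\lambda}\le C\norm{v_n}_1,\qquad \norm{v_n}_1\ge\norm{v_n(0)}\ge c^n.
\]
The second inequality forces $\norm{v_{n+1}}_1\ge\frac c2\norm{v_n}_1$ for infinitely many $n$. For these $n$, the maps $v_{n+1}/\norm{v_{n+1}}_1$ are uniformly bounded on $\D_{\abs\lambda}$. A subsequence thus converges to a holomorphic map $v\not\equiv0$. By \eqref{eq:persist}, $v(a)$ belongs to the line $E^s(a)$ for every $a\in A\cap\D$. Dividing $v$ by a power of $\tau$, we contradict Theorem~\ref{thm:line} again. \qed

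\subsection{No invariant connection}\label{ss:conn}
Let $\mathcal V\simeq\C^4$ be the space of symmetric bilinear maps $\Gamma\colon\C^2\times\C^2\to\C^2$ with $\tr\Gamma(v,\cdot)=0$ for all $v$. A map $z\mapsto\Gamma_z\in\mathcal V$ defines a torsion-free connection $\nabla_vw=Dw(v)+\Gamma(v,w)$. Its image $\Gamma'$ under $f$ is given by
\begin{equation}\label{eq:rule}
\Gamma'_{f(z)}(Df_zv,Df_zw)=Df_z\Gamma_z(v,w)-D^2f_z(v,w).
\end{equation}
Since $\jac(f)$ is constant, $Df^{-1}D^2f$ takes values in $\mathcal V$. So \eqref{eq:rule} defines a polynomial automorphism $\hat f$ of $\C^2\times\mathcal V$, which is affine on the fibers. A map $\Gamma^u\colon\C\to\mathcal V$ is \emph{invariant} if $\hat f(\psi^u(t),\Gamma^u(t))=(\psi^u(\lambda t),\Gamma^u(\lambda t))$. Invariance along $\psi^s$ is defined likewise.

\begin{pro}\label{pro:conn}
There are no invariant entire maps $\Gamma^u,\Gamma^s\colon\C\to\mathcal V$ such that $\Gamma^u(t)=\Gamma^s(s)$ for all $(t,s)\in H$.
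\end{pro}

\begin{proof}
Otherwise, apply Lemma~\ref{lem:growth}, Theorem~\ref{E} and Lemma~\ref{lem:graph} to $(\psi^u,\Gamma^u)$ and $(\psi^s,\Gamma^s)$. We obtain an $f$-invariant polynomial connection $\Gamma\colon\C^2\to\mathcal V$. Its curvature is given by a trace-free polynomial matrix $\mathcal R$, which satisfies $\jac(f)\,\mathcal R\circ f=Df\,\mathcal R\,Df^{-1}$.

Suppose $\mathcal R\not\equiv0$. Then the eigenlines of $\mathcal R$ form a surface in $\C^2\times\PP^1$ with one or two components dominating $\C^2$. Each of these is invariant under the map induced by $Df^2$. This contradicts Lemma~\ref{lem:graph} and (F3).

So the connection is flat and torsion-free. Consider the entire functions $h$ on $\C^2$ such that $h(p)=0$ and $dh$ is parallel. They form an $f^*$-invariant space, which $h\mapsto dh_p$ identifies with $T^*_p\C^2$. Hence one of them satisfies $h\circ f=\lambda h$ and $dh_p(\dot\psi^u(0))=1$. Then $h(\psi^u(t))=t$ and $h\circ\psi^s=0$, which is incompatible with $H\neq\emptyset$.
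\end{proof}

\section{Conjugacies that are conformal in one direction}\label{sec:conf}

Let $\varphi$ be as in Theorem~\ref{B}, with $p$ fixed, and let $q=\varphi(p)$. We take $f$ and $g$ to be compositions of H\'enon maps. They have the same entropy on $J^*$, hence the same degree $d$. It suffices to show that $\varphi$ extends to a polynomial or antipolynomial automorphism. Indeed, by the Zariski density of $J^*$, the extension conjugates the original maps. Objects attached to $(g,q)$ carry an index $g$.

\subsection{Linearity along the invariant manifolds}

\begin{lem}\label{lem:LM}
The point $q$ is a saddle, with $\abs{\lambda_g}=\abs\lambda$ and $\abs{\nu_g}=\abs\nu$. There is an invertible $\R$-linear map $L\colon\C\to\C$, which is $\C$-linear if $A$ is real, such that:
\begin{enumerate}[\rm(1)]
\item $L(\lambda t)=\lambda_gL(t)$ for $t\in\C$, and $\varphi(\psi^u(a))=\psi^u_g(La)$ for $a\in A$.
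\end{enumerate}
There is a map $M$ with the mirror properties. Moreover:
\begin{enumerate}[\rm(1)]\setcounter{enumi}{1}
\item $(L\times M)(H)\subset H_g$, and for all $a\in A$, $b\in B$ and $\tau\in\C$,
\[
L(\kappa_b\tau)=\kappa^g_{Mb}L(\tau),\qquad M(\kappa'_a\tau)=\kappa'^g_{La}M(\tau).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $e_u=\dot\psi^u(0)$. For $a\in A$, \eqref{eq:diff} gives
\begin{equation}\label{eq:exp}
\varphi(\psi^u(\lambda^{-n}a))=q+T(\lambda^{-n}ae_u)+o(\abs\lambda^{-n}).
\end{equation}
Apply $g$, compare with \eqref{eq:exp} for $\lambda a$, and let $\lambda^n/\abs\lambda^n\to1$. We get $Dg_qT(te_u)=T(\lambda te_u)$ for $t\in A$, hence for $t$ in the real span $\Sigma$ of $A$. So $T(\Sigma e_u)$ is exponentially contracted by the iterates of $Dg_q^{-1}$. Together with the mirror statement, this shows that $q$ is a saddle.

We can therefore write $T(te_u)=L(t)\dot\psi^u_g(0)$ on $\Sigma$. If $\Sigma$ is a line, extend $L$ by $\C$-linearity. Then $L(\lambda t)=\lambda_gL(t)$ on $\C$, so $\abs{\lambda_g}=\abs\lambda$. The point $\varphi(\psi^u(a))$ lies in $W^u(q)$; call $a'$ its parameter. By \eqref{eq:exp}, $\lambda_g^{-n}a'=L(\lambda^{-n}a)+o(\abs\lambda^{-n})$, whence $a'=La$. This proves (1).

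For (2), we may assume by invariance that $b$ is small. Take a small $a\in A$, and let $z_n=\gamma^b_n(\tau_n(a))$ as in \eqref{eq:persist}. This is a transverse homoclinic point, and the points $f^{-j}(z_n)$, $0\le j\le n$, stay close to $p$. So their images under $\varphi$ stay in $\mathbb B_g$. Since $\varphi(z_n)\to(La,0)$, the estimate \eqref{eq:passage} for $g$ gives
\[
x(\varphi(f^{-n}z_n))=\lambda_g^{-n}(La+o(1)).
\]
On the other hand, $\varphi(f^{-n}z_n)=\psi^u_g\big(Lt_b+\lambda_g^{-n}L(\kappa_b\tau_n)\big)$ by (1). With $c=(x\circ\psi^u_g)'(Lt_b)$, we obtain $cL(\kappa_ba)=La$. So $c\neq0$, which means that $(Lt_b,Mb)\in H_g$, and $\kappa^g_{Mb}=1/c$. The identity extends to $\C$ by linearity. The one for $M$ is its mirror version.
\end{proof}

Define $\varphi^u$ on $W^u(p)$ and $\varphi^s$ on $W^s(p)$ by
\[
\varphi^u\circ\psi^u=\psi^u_g\circ L,\qquad \varphi^s\circ\psi^s=\psi^s_g\circ M.
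\]
Both maps conjugate $f$ to $g$, and both agree with $\varphi$ at transverse homoclinic points. By Lemma~\ref{lem:LM}(2),
\begin{equation}\label{eq:plaquemap}
\varphi^u\circ\gamma^b_n=\gamma^{Mb}_{g,n}\circ L .
\end{equation}

\subsection{Transverse expansions}
In this subsection all maps are read in the charts at $p$ and $q$. For small $a\in A$, write the germ of $\psi^s$ at $s_a$ as a graph
\[
x=\sigma_a(y)=a+\mu_ay+O(y^2).
\]
A \emph{$k$-approximation} is a real-analytic germ $\Phi\colon(\C^2,p)\to(\C^2,q)$ such that
\begin{enumerate}[(i)]
\item $g\circ\Phi-\Phi\circ f=O(\abs y^k)$ near $p$;
\item for each small $a\in A$, $(\varphi^s-\Phi)(\sigma_a(y),y)=O(\abs y^k)$ as $y\to0$.
\end{enumerate}
No uniformity in $a$ is required in (ii). The function in (ii) is real-analytic in $y$, and we denote by $P_a(y)$ its homogeneous term of degree $k$ in $(y,\overline y)$. By Lemma~\ref{lem:LM}, $\Phi_1(x,y)=(Lx,0)$ is a $1$-approximation, for which
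\begin{equation}\label{eq:P1}
P_a(y)=\big(\mu^g_{La}M(y)-L(\mu_ay),\ M(y)\big).
\end{equation}

\begin{lem}\label{lem:key}
Let $\Phi$ be a $k$-approximation. Assume that $A$ is not real (resp.\ that $L$ and $\Phi$ are holomorphic). There is $r>0$ such that, for every $b\in B$:
\begin{enumerate}[\rm(1)]
\item $(\varphi^u-\Phi)\circ\gamma^b_n=O(\abs\nu^{kn})$ uniformly on $\D_r$;
\item on $A\cap\D_r$, the map $a\mapsto P_a(b)$ is the restriction of a real-analytic (resp.\ holomorphic) map on $\D_r$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h_n=(\varphi^u-\Phi)\circ\gamma^b_n$. We treat $\tau$ and $\overline\tau$ as independent variables. Fix a small $r$, independent of $b$. By \eqref{eq:plaquemap} and \eqref{eq:curves}, for large $n$ both terms of $h_n$ extend holomorphically to the bidisk $\D_{\abs\lambda r}^2$, with values close to $q$. In the holomorphic case they do not depend on the second variable. Let $\norm\cdot_r$ be the supremum norm on $\D_r^2$.

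We have
\[
h_{n+1}(\lambda\tau)=\big(g\circ\varphi^u-g\circ\Phi\big)(\gamma^b_n(\tau))+\big(g\circ\Phi-\Phi\circ f\big)(\gamma^b_n(\tau)).
\]
By (i), the power series of $g\circ\Phi-\Phi\circ f$ lies in the ideal $(y,\overline y)^k$. By Lemma~\ref{lem:incl}, $y\circ\gamma^b_n=O(\abs\nu^n)$. Since $g$ is holomorphic, the identity extends to the bidisk and gives
\begin{equation}\label{eq:doubling}
\abs\nu^{-k(n+1)}\norm{h_{n+1}}_{\abs\lambda r}\le C(\beta_n+1),\quad\text{where }\beta_n=\abs\nu^{-kn}\norm{h_n}_r.
\end{equation}
Next let $a\in A\cap\D_r$. The point $\gamma^b_n(\tau_n(a))$ is a transverse homoclinic point on the graph of $\sigma_a$, and its $y$-coordinate is $\nu^n(b+o(1))$. There $\varphi^u=\varphi^s$. With $\omega=\nu/\abs\nu$, it follows that
\begin{equation}\label{eq:pointwise}
\abs\nu^{-kn}h_n(\tau_n(a))=P_a(\omega^nb)+o(1).
\end{equation}

Suppose that $(\beta_n)$ is unbounded. Choose indices $n$ such that $\beta_{n+1}\ge\beta_n$ and $\beta_{n+1}\to\infty$. By \eqref{eq:doubling}, the maps $h_{n+1}/\norm{h_{n+1}}_r$ are uniformly bounded on $\D^2_{\abs\lambda r}$. A subsequence converges to some $h$ with $\norm h_r=1$. By \eqref{eq:pointwise}, $h(a,\overline a)=0$ for all $a\in A\cap\D_r$. This contradicts Lemma~\ref{lem:dich} (resp.\ the identity theorem). So (1) holds.

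By \eqref{eq:doubling} again, the maps $\abs\nu^{-kn}h_n$ form a normal family. Take a convergent subsequence along which $\omega^n\to1$. By \eqref{eq:pointwise}, its limit is the map required in (2).
\end{proof}

\subsection{One conformal direction is enough}

\begin{pro}\label{pro:conf}
If $L$ or $M$ is $\C$-linear, then $\varphi$ is the restriction of a polynomial automorphism.
\end{pro}

\begin{proof}
By symmetry we may assume $L(t)=ct$. Apply Lemma~\ref{lem:key} to $\Phi_1$. By \eqref{eq:P1}, for each $b\in B$ the function
\[
a\longmapsto\frac{M(b)}b\,\mu^g_{ca}-c\,\mu_a
\]
on $A\cap\D_r$ extends holomorphically to $\D_r$. Suppose that $M(b)/b$ takes two distinct values on $B$. Solving a linear system, we find that $a\mapsto\mu_a$ extends holomorphically. This contradicts Theorem~\ref{thm:line}. So $M(b)=c'b$ on $B$, for some constant $c'$.

The entire curves $t\mapsto(\psi^u(t),\psi^u_g(ct))$ and $s\mapsto(\psi^s(s),\psi^s_g(c's))$ therefore agree on $H$. They form a pair of finite type, because $d$, $\abs\lambda$ and $\abs\nu$ are the same for $f$ and $g$. By Theorem~\ref{E}, the Zariski closure of the first one is an irreducible surface in $\C^2\times\C^2$. It dominates both factors and is invariant under $f\times g$. Applying Lemma~\ref{lem:graph} to both projections, we see that it is the graph of a polynomial automorphism. This automorphism agrees with $\varphi$ at transverse homoclinic points, hence on $J^*_f$.
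\end{proof}

\subsection{Proof of Theorem~\ref{D}}
Let $f$ be unstably real. By \cite[Prop. 2.2]{CD2}, the support of $\Delta(G^+\circ\psi^u)$ lies in a line through $0$. This support contains $A$ \cite[\S 2.1]{CD2}, so $A$ is real.

Take $g=\overline f$ and $\varphi(z)=\overline z$. Since $A$ is real, the map $L$ of Lemma~\ref{lem:LM} is $\C$-linear. Proposition~\ref{pro:conf} gives $\Phi\in\Aut(\C^2)$ with $\Phi(z)=\overline z$ on $J^*$. The antipolynomial automorphism $\iota(z)=\overline{\Phi(z)}$ fixes $J^*$ pointwise. By Zariski density, $\iota^2=\mathrm{id}$ and $\iota\circ f\circ\iota=f$.

The affine plane has no non-trivial real form \cite{Kambayashi}. In other words, every antipolynomial involution of $\C^2$ is conjugate to $z\mapsto\overline z$ by an element of $\Aut(\C^2)$. After such a conjugacy, $f$ has real coefficients and $J^*\subset\R^2$. The statement on entropy follows from (F2). \qed

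\section{Non-conformal conjugacies}\label{sec:nonconf}

\subsection{Jets at homoclinic points}
We keep the setting of Section~\ref{sec:conf}, and assume that neither $A$ nor $B$ is real.

\begin{lem}\label{lem:approx}
For every $k\ge2$ there is a $k$-approximation $\Phi_k$ whose differential at $p$ is triangular, with diagonal entries $L$ and $M$.
\end{lem}

\begin{proof}
We argue by induction, starting from $\Phi_1$. Let $P_a$ be associated with $\Phi_k$. By the mirror version of Lemma~\ref{lem:dich}, a homogeneous polynomial of degree $k$ in $(y,\overline y)$ is determined linearly by its values on a fixed finite subset of $B$. Lemma~\ref{lem:key}(2) then shows that $P_a(y)=P(a,y)$, where $P$ is real-analytic, and homogeneous of degree $k$ in $(y,\overline y)$. Put $\Phi_{k+1}=\Phi_k+P$. It satisfies (ii) at order $k+1$.

Since $\varphi^s$ conjugates $f$ to $g$, the germ $F=g\circ\Phi_{k+1}-\Phi_{k+1}\circ f$ is $O(\abs y^{k+1})$ on the graph of $\sigma_a$, for each small $a\in A$. Expand $F$ in homogeneous terms with respect to $(y,\overline y)$. If the lowest term had degree at most $k$, its coefficients would vanish for all small $x\in A$. This is excluded by Lemma~\ref{lem:dich}. So (i) holds at order $k+1$. The form of the differential follows from \eqref{eq:P1}.
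\end{proof}

For $t\in\C$, let $\Phi^t$ be the germ of $g^N\circ\Phi_4\circ f^{-N}$ at $\psi^u(t)$, with $N$ large. By (i), its $3$-jet at $\psi^u(t)$ does not depend on $N$. The mirror construction gives germs $\Psi^s$ at the points $\psi^s(s)$.

\begin{lem}\label{lem:match}
For $(t,s)\in H$, the germs $\Phi^t$ and $\Psi^s$ have the same $3$-jet.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:key}(1) and invariance, $(\varphi^u-\Phi^t)\circ\gamma^b_n=O(\abs\nu^{4n})$ near $t$. Likewise $(\varphi^s-\Psi^s)\circ\eta^a_m=O(\abs\lambda^{-4m})$ near $s$. Since $\varphi^u=\varphi^s$ at $z^{a,b}_{m,n}$, Lemma~\ref{lem:product} applies to $\Phi^t-\Psi^s$ with $k=4$.
\end{proof}

\subsection{The connection of a non-conformal germ}\label{ss:mixed}
We return to the standard coordinates of $\C^2$. Let $\Phi$ be a germ of real-analytic diffeomorphism, with inverse $\chi$. Write $\partial_i$ and $\overline\partial_j$ for the Wirtinger derivatives. Say that $\Phi$ is \emph{mixed} if $(\partial_1\chi,\partial_2\chi)$ and $(\overline\partial_1\chi,\overline\partial_2\chi)$ are both bases of $\C^2$. This property is preserved by composition with biholomorphisms on either side.

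For a mixed germ, define a $\C$-bilinear map $\widetilde\Gamma_z$ at $z=\chi(\zeta)$ by
\[
\widetilde\Gamma_z\big(\partial_i\chi(\zeta),\overline\partial_j\chi(\zeta)\big)=-\partial_i\overline\partial_j\chi(\zeta),\qquad i,j\in\{1,2\}.
\]
It does not change if $\Phi$ is replaced by $g\circ\Phi$. If $\Phi$ is replaced by $\Phi\circ f^{-1}$, it transforms by \eqref{eq:rule}, because
\[
\partial_i\overline\partial_j(f\circ\chi)=Df\,\partial_i\overline\partial_j\chi+D^2f(\partial_i\chi,\overline\partial_j\chi).
\]
There is a $\mathrm{GL}_2(\C)$-equivariant projection from bilinear maps onto $\mathcal V$: symmetrize, then subtract $\frac13(\ell(v)w+\ell(w)v)$, where $\ell$ is the trace of the symmetrized map. Let $\Gamma_\Phi$ be the projection of $\widetilde\Gamma$. Since $Df^{-1}D^2f\in\mathcal V$, it has the same two transformation properties. It is real-analytic, and its value at a point depends only on the $2$-jet of $\Phi$ there.

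The map $\Gamma\mapsto Q$, where $Q(v)=\det(v,\Gamma(v,v))$, is an isomorphism from $\mathcal V$ onto the space of cubic forms. Indeed both spaces have dimension $4$, and $Q=0$ forces $\Gamma(v,v)=\ell(v)v$ for a linear form $\ell$, which the trace condition kills. Let $Q_z$ correspond to $\Gamma_\Phi$ at $z$, and set
\[
R_z(w;v)=\sum_j\overline{w_j}\,\frac{\partial Q_z(v)}{\partial\overline z_j}.
\]
This depends only on the $3$-jet of $\Phi$ at $z$. The last term in \eqref{eq:rule} is holomorphic in $z$. So, when $\Phi$ is replaced by $g\circ\Phi\circ f^{-1}$, the new tensor $R'$ satisfies
\begin{equation}\label{eq:R}
R'_{f(z)}(Df_zw;Df_zv)=\jac(f)\,R_z(w;v).
\end{equation}

\subsection{Proof of Theorem~\ref{B}}
If $L$ or $M$ is $\C$-linear, Proposition~\ref{pro:conf} applies. If one of them is antilinear, it applies to the conjugacy $z\mapsto\overline{\varphi(z)}$ between $f$ and $\overline g$. Suppose then that $L$ and $M$ are both neither linear nor antilinear. We derive a contradiction.

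By Lemma~\ref{lem:LM}, neither $A$ nor $B$ is real. By Lemma~\ref{lem:approx}, all the germs $\Phi^t$ and $\Psi^s$ are mixed. Evaluating the objects of \S\ref{ss:mixed} at $\psi^u(t)$ and $\psi^s(s)$, we get real-analytic maps $\Gamma^u,Q^u,R^u$ and $\Gamma^s,Q^s,R^s$ on $\C$. They agree on $H$ by Lemma~\ref{lem:match}, and $\Gamma^u$, $\Gamma^s$ are invariant. In view of Proposition~\ref{pro:conn} and by symmetry, it suffices to show that $Q^u$ is holomorphic. Put
\[
Q'_t=\frac{\partial Q^u}{\partial\overline t}(t)=R^u(t)(\dot\psi^u(t);\,\cdot\,).
\]
For $(t,s)\in H$, write
\[
Q'_t\big(v_1\dot\psi^u(t)+v_2\dot\psi^s(s)\big)=\sum_{i=0}^3c_i(t,s)\,v_1^iv_2^{3-i}.
\]
Since $\jac(f)=\lambda\nu$, Equation~\eqref{eq:R} gives
\[
\abs{c_i(\lambda t,\nu s)}=\abs\lambda^{-i}\abs\nu^{i-2}\,\abs{c_i(t,s)}.
\]
By \eqref{eq:curves}, as $n\to\pm\infty$ the vectors $\dot\psi^u(\lambda^nt)$ and $\dot\psi^s(\nu^ns)$ converge to non-zero multiples of $\dot\psi^u(0)$ and $\dot\psi^s(0)$. The tensors $R^u(\lambda^nt)=R^s(\nu^ns)$ also converge in both time directions. So $c_i(\lambda^nt,\nu^ns)$ is bounded for $n\in\Z$. For $i=0,2,3$ the factor $\abs\lambda^{-i}\abs\nu^{i-2}$ differs from $1$, hence $c_i=0$. Moreover, $\abs{c_1}$ is constant along each orbit.

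Suppose that $c_1(t,s)\ne0$ for some $(t,s)\in H$. Letting $n\to-\infty$, we see that $Q'_0$ is a non-zero multiple of $v_1v_2^2$ in the basis $(\dot\psi^u(0),\dot\psi^s(0))$. Its simple root in $\PP^1$ continues to a simple root $E(t)$ of $Q'_t$, which is real-analytic near $t=0$. For small $a\in A$, the only simple root of $Q'_a=c_1v_1v_2^2$ is $E^s(a)$. This contradicts Theorem~\ref{thm:line}.

Thus $Q'_a=0$ for all $a\in A$. By Lemma~\ref{lem:dich}, $Q'\equiv0$, so $Q^u$ is holomorphic. \qed

\subsection{Proof of Theorem~\ref{A}}
A $C^1$ conjugacy induces a bijection between saddle points, so it maps $J^*_f$ onto $J^*_g$. The first assertion thus follows from Theorem~\ref{B}.

Let $\varphi$ be real-analytic. Composing it with the inverse of the automorphism given by Theorem~\ref{B}, we may assume that $g=f$ and that $\varphi$ is the identity on $J^*$. If neither $A$ nor $B$ is real, then $\varphi=\mathrm{id}$ by Lemma~\ref{lem:product}.

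Otherwise, the proof of Theorem~\ref{D} provides an antipolynomial involution $\iota$ that commutes with $f$ and fixes $J^*$ pointwise. It acts as a reflection on both parameters $t$ and $s$. Rotating $\psi^u$ and $\psi^s$, we may assume that it acts by $t\mapsto\overline t$ and $s\mapsto\overline s$. Then $A,B\subset\R$, and $\lambda,\nu$ are real.

In the parameter $t$, the map $\varphi$ commutes with $t\mapsto\lambda t$ and is differentiable at $0$, so it is $\R$-linear. It fixes $A$ pointwise, so it has the form $t\mapsto\beta t+(1-\beta)\overline t$. Likewise it acts on $W^s(p)$ by $s\mapsto\beta's+(1-\beta')\overline s$. At $p$ and at each transverse homoclinic point, the $\C$-linear part $\partial\varphi$ of the differential thus has eigenvalue $\beta$ in the unstable direction and $\beta'$ in the stable one. If $\beta\ne\beta'$, the line spanned by $(\partial\varphi_{\psi^u(t)}-\beta\,\mathrm{id})\dot\psi^s(0)$ contradicts Theorem~\ref{thm:line}. So $\beta=\beta'$.

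Suppose $\beta\notin\{0,1\}$. Then $\varphi$ is mixed near $p$, hence all along $W^u(p)$ and $W^s(p)$. The restrictions of $\Gamma_\varphi\circ\psi^u$ and $\Gamma_\varphi\circ\psi^s$ to $\R$ extend holomorphically near $0$. By invariance, they extend to invariant entire maps. These agree on $H\subset\R^2$, which contradicts Proposition~\ref{pro:conn}.

Therefore $\varphi$ coincides with $\mathrm{id}$ or with $\iota$ on $W^u(p)$, hence on its closure $J^-$. No proper real-analytic subset of $\C^2$ contains $J^-$ \cite[Thm 5.6]{CD2}. So $\varphi=\mathrm{id}$ or $\varphi=\iota$. \qed

\appendix

\section{Counting plaques}\label{app}

We prove Proposition~\ref{pro:plaques}. It is a discrete form of the laminarity of the Green currents \cite{BLS}, for which we give a direct argument. The use of the Green function to measure unstable disks is borrowed from \cite{BS8}.

\smallskip
\noindent\textbf{Step 1.-- Scales.}
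The subharmonic function $u=G^+\circ\psi^u$ satisfies $u(\lambda t)=d\,u(t)$. It is not identically zero, since otherwise $\psi^u$ would be bounded. As $u\geq0$ and $u(0)=0$, it is not harmonic near $0$. It is harmonic where it is positive. So the restriction $\sigma$ of its Riesz measure to $Z=\overline\D\cap\{u=0\}$ is non-zero.

For $t\in Z$, let $r_n(t)$ be the distance from $t$ to $\{u\ge d^{-n}\}$. These functions are continuous, positive, uniformly bounded, and decreasing in $n$. Jensen's formula gives
\begin{equation}\label{eq:jensen}
\sigma\big(D(t,\tfrac58r_n(t))\big)\le3d^{-n}.
\end{equation}
The set $\{r_n>d^{-n/4}\}$ is covered by $O(d^{n/2})$ disks of radius $\frac12d^{-n/4}$ centered in it. Its measure is therefore $O(d^{-n/2})$. By the Borel--Cantelli lemma, for $\sigma$-almost every $t$ we have $r_n(t)\le d^{-n/4}$ for all large $n$.

The maps $\phi_{n,t}(\zeta)=\psi^u(\lambda^n(t+r_n(t)\zeta))$ send $\D$ into the compact set $K^-\cap\{G^+\le1\}$. The function $G^+\circ\phi_{n,t}$ vanishes at $0$ and takes the value $1/d$ at a point of modulus $r_{n+1}(t)/r_n(t)$. By the Schwarz lemma and the uniform continuity of $G^+$ on compact sets, $r_{n+1}/r_n$ is bounded below by a positive constant.

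Fix $N$ with $d^{N/4}\ge100$. The non-negative functions $\ell_n=\log(r_n/r_{n+N})$ are uniformly bounded. By telescoping,
\[
\liminf_{n\to\infty}\frac1n\sum_{j<n}\ell_j\ge\log100\qquad\sigma\text{-almost everywhere.}
\]
So almost every $t$ belongs to $Z_n=\{r_n\ge10r_{n+N}\}$ for a set of indices $n$ whose lower density is at least a fixed positive constant. By Fatou's lemma there is $c>0$ such that $\sigma(Z_n)\ge c$ for infinitely many $n$.

Fix such an $n$. Vitali's covering lemma gives disjoint disks $D(t_i,\frac18r_n(t_i))$, with $t_i\in Z_n$, whose fivefold enlargements cover $Z_n$. By \eqref{eq:jensen} there are at least $cd^n/3$ of them.

\smallskip
\noindent\textbf{Step 2.-- From disks to plaques.}
Let $\mathcal K$ be the family of holomorphic maps $\phi\colon\D\to K^-\cap\{G^+\le1\}$ such that
\[
G^+(\phi(0))=0\quad\text{and}\quad\max_{\overline\D_{1/10}}G^+\circ\phi\ge d^{-N}.
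\]
It is compact, does not depend on $n$, and contains all the $\phi_{n,t_i}$.

For $\phi\in\mathcal K$, the Riesz measure of $G^+\circ\phi$ charges $\D_{1/8}$, and it has no atoms. Its support thus contains a point of $\D_{1/8}$ where $\phi$ is an immersion. By (F2), $\phi$ crosses $W^s(p)$ transversally at some $\zeta_0\in\D_{1/8}$. By Lemma~\ref{lem:incl}, there are $j$ and $\kappa$ such that $\zeta_0+\kappa\lambda^{-j}\overline\D_3\subset\D_{1/8}$ and $f^j(\phi(\zeta_0+\kappa\lambda^{-j}\tau))$ is at distance less than $1/10$ from $(\tau,0)$ on $\overline\D_3$. This property persists for nearby maps $\phi$. By compactness, finitely many values of $j$ suffice for all of $\mathcal K$.

A fixed proportion of the $\phi_{n,t_i}$ therefore share the same $j$. By Rouch\'e's theorem, each of the corresponding sets $f^j(\phi_{n,t_i}(\D_{1/8}))$ contains a horizontal plaque. These plaques are disjoint, since $\psi^u$ is injective. Discarding the one that contains $p$, if any, we obtain a family $\mathcal U$ satisfying (1) when $n$ is large.

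\smallskip
\noindent\textbf{Step 3.-- Non-concentration.}
Let $y=\upsilon_0(x)$ and $y=\upsilon(x)$ be distinct $\delta$-close plaques of $\mathcal U$. The bounds on slopes give $\abs{\upsilon-\upsilon_0}\le2\delta$ at some point of $\D_{1/10}$. The function $-\log\abs{\upsilon-\upsilon_0}$ is positive and harmonic on $\D_2$. By Harnack's inequality, $\abs{\upsilon-\upsilon_0}\le(2\delta)^{1/9}$ on $\D$.

For $0\le j\le n$, let $F_0,F\colon\D\to\C^2$ be the parametrizations by $x$ of the images of these plaques under $f^{-j}$. They take values in a fixed compact set of the form $K^-\cap\{G^+\le C\}$. Let $\Lambda>1$ be a Lipschitz constant for $f^{\pm1}$ on a ball containing this set. Then
\[
\norm{F_0'(0)}\ge c_1\Lambda^{-j},\qquad\norm{F-F_0}\le C_1\Lambda^j\delta^{1/9}.
\]
Choose an affine function $\ell$, with linear part of norm $1$, such that $\ell(F_0(0))=0$ and $\abs{(\ell\circ F_0)'(0)}=\norm{F_0'(0)}$. Since $\ell\circ F_0$ is uniformly bounded, we have $\abs{\ell\circ F_0}\ge c_3\Lambda^{-2j}$ on the circle $\abs x=c_2\Lambda^{-j}$, for suitable constants $c_2,c_3>0$. By Rouch\'e's theorem, there is $c_4>0$ such that $\ell\circ F$ vanishes somewhere in $\D$ as soon as
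\begin{equation}\label{eq:j}
\delta^{1/9}\le c_4\Lambda^{-3j}.
\end{equation}
Distinct plaques give distinct zeros of $\ell\circ\psi^u$ in $\D_{C\abs\lambda^{n-j}}$. By Lemma~\ref{lem:riesz} applied to $(1,\psi^u)$, there are $O(d^{n-j})$ such zeros, uniformly in $\ell$.

Take the largest $j\le n$ satisfying \eqref{eq:j}. If there is none, then $\delta>c_4^9$ and (2) is trivial. Otherwise, the number of plaques that are $\delta$-close to a given one is $O(\delta^\alpha d^n+1)$, with $\alpha=\log d/(27\log\Lambda)$. Together with (1), this proves (2). \qed

\end{document}
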